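# Equivalence of probabilistic programs with loops and linear recursion, and of unambiguous linear grammars

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that equivalence of weighted linear context-free grammars over ℚ is decidable in deterministic polynomial time. In particular, so is language equivalence of unambiguous linear grammars. The result extends to grammars writing on k tapes, in polynomial time for each fixed k. It therefore decides whether two probabilistic register programs with loops and linear recursion agree under every interpretation of their actions. It also derandomises identity testing for noncommutative skew circuits. The proof represents words by iterated integrals, so that multiplication by a letter on either side is expressed through one Noetherian algebra.

## 1. Introduction

Bonchi and Cioffo [BC] identify probabilistic tape diagrams with stochastic matrices of subdistributions of string diagrams. This gives a normal form for loop-free probabilistic programs, and they propose iteration as the next step. With iteration or recursion, the entries become infinite distributions, and the basic question is whether two of them are equal.

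For recursive programs this is a classical problem. Equivalence of probabilistic pushdown automata is interreducible with *multiplicity equivalence* of context-free grammars, which asks whether every word has the same number of derivations in two grammars [FJKW]. Its decidability is a long-standing open problem, as is that of equivalence of unambiguous grammars [BCNSW, Mak]. We solve both problems for *linear* grammars, in which each rule has at most one nonterminal on its right-hand side.

### Previous results

- **Automata.** Equivalence of weighted automata over ℚ is in P [Sch, Tz]. For multitape automata it is decidable by Harju and Karhumäki [HK]. For a fixed number of tapes it is in coRP [Wo], and even in P [ACM].
- **Linear grammars with a marked centre.** If a special letter shows where each derivation ends, multiplicity equivalence reduces to the two-tape case of [HK]; see [BCNSW, §V].
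- **Deterministic machines.** Equivalence is decidable for deterministic finite-turn pushdown automata [Va], and for all deterministic pushdown automata [Sé1]. For a fixed number of turns it is in coNP [Sé2].
- **Identity testing.** Polynomial-size hitting sets for noncommutative formulas and branching programs were found in 2026 [OAI, BL+]. Skew circuits are exponentially more powerful than branching programs (see [LMS]). They admit a randomised test [BW].

To my knowledge, even decidability was open for linear grammars with an unmarked centre. The difficulty is that two grammars may put the centre of the same word in unrelated places, as X → aXa | a | ε and Y → aY | ε do.

### Results

Let K be a field and let W = Σ₁\* × ⋯ × Σₖ\*, with disjoint finite alphabets. We regard a letter of Σᵢ as the element of W that is empty on the other tapes. The total length of w ∈ W is |w|. A *series* is a formal sum F = Σ F(w)w with coefficients in K.

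A *k-tape linear grammar with s nonterminals* consists of a row α and a column β of length s, and of s × s matrices A_a, B_a for each letter a, all over K. By induction on length, a unique column Y of series satisfies

$$Y=\beta+\sum_a\big(A_a\,(aY)+B_a\,(Ya)\big).\tag{1}$$

The grammar defines F = αY. The difference of two such series is defined by the disjoint union of their grammars, so equivalence reduces to testing F = 0.

**Theorem 1.** *Let K have characteristic zero. Let F ≠ 0 be defined by a k-tape linear grammar with s nonterminals and alphabets of size at most σ, where σ ≥ 2. Then F(w) ≠ 0 for some w with*

$$|w|<(20k^2\sigma s)^{2^{5k+4}}.$$

*Over ℚ, whether F = 0 is decidable in deterministic time $L^{2^{O(k)}}$, where L is the input length.*

The case B_a = 0 is that of multitape automata. For one tape, a second and independent proof gives a much smaller exponent over every field.

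**Theorem 2.** *Over any field, if F ≠ 0 is defined by a one-tape linear grammar with s nonterminals, then F(w) ≠ 0 for some w with |w| ≤ 21s⁷.*

Section 6 defines the machine models and deduces the following.

**Corollary 3.** *Multiplicity equivalence of linear context-free grammars with finite multiplicities is in P. So is language equivalence of unambiguous linear grammars, and of unambiguous one-turn pushdown automata.*

**Corollary 4.** *It is decidable whether two probabilistic k-register programs with uninterpreted in-place actions, loops and linear recursion are equivalent under all interpretations. For fixed k the problem is in P.*

**Corollary 5.** *From m and s in unary, one can compute in deterministic polynomial time a single m-tuple of rational matrices with the following property. In characteristic zero, no nonzero polynomial computed by a noncommutative skew circuit of size s in m variables vanishes at that tuple.*

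These results do not cover nonlinear recursion, or tapes whose generators create or destroy wires. Nor do they give a finite equational axiomatisation.

### Sources of the ideas

Representing words by iterated integrals goes back to Chen [Ch]. In [OAI, BL+] it is used for identity testing, together with a Wronskian estimate that needs a small space of left quotients. Linear grammars have no such space. The new ingredient here is that left *and right* multiplication can both be expressed through a single Noetherian algebra. This was suggested by Makar-Limanov's free subalgebra of the Weyl skew field [ML]. Deciding equivalence by an ascending chain condition is the "Hilbert method" (see [BDSW]). Theorem 2 combines linear algebra over skew fields, as in [HK], with generic matrices, as in [Wo].

## 2. Words as power series

In Sections 2–4, K has characteristic zero. We begin with one tape and the alphabet {0,1}. On K[x₀,x₁][[u]], consider the operators

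$$Jg=\int_0^u g\,du,\qquad \delta=x_0^2\frac{\partial}{\partial x_0}+x_1^2\frac{\partial}{\partial x_1}.$$

Put $\varphi_a=x_a/(1-ux_a)$, and define

$$I_\varepsilon=1,\qquad I_{aw}=J(\varphi_aI_w).\tag{2}$$

Then $I_w$ is divisible by $u^{|w|}$. Equation (2) describes how to add a letter on the left. The next lemma describes how to add one on the right.

**Lemma 6.** *For every word w and letter a,*

$$I_{wa}=J\delta\,I_{wa}+Jx_a\,I_w.\tag{3}$$

*Proof.* Let ∇ = ∂/∂u − δ. This is a derivation. It kills φ_a, because ∂φ_a/∂u and δφ_a both equal φ_a². Since δ commutes with J, we have

$$\nabla Jg=J\nabla g+g|_{u=0}.$$

We show by induction on |w| that $\nabla I_{wa}=x_aI_w$. For w = ε, we have ∇Jφ_a = φ_a(0) = x_a. For w = bv, the series $I_{va}$ vanishes at u = 0, so

$$\nabla I_{bva}=\nabla J(\varphi_bI_{va})=J(\varphi_b\nabla I_{va})=x_aJ(\varphi_bI_v)=x_aI_{bv}.$$

Now apply J to $\nabla I_{wa}=x_aI_w$. Since $I_{wa}$ vanishes at u = 0, the result is (3). ∎

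The following fact and its proof are standard; see for example [BL+].

**Lemma 7.** *The series $I_w$ are linearly independent over K(x₀,x₁,u).*

*Proof.* Suppose Σ c_w I_w = 0 is a nontrivial relation. Choose it so that the largest length d of a word occurring is minimal, and then so that the number of words of length d is minimal. Clearly d ≥ 1. Scale the relation so that $c_{bv}=1$ for some word bv of length d.

Differentiating with respect to u gives

$$\sum_w\big(c_w'+c_{0w}\varphi_0+c_{1w}\varphi_1\big)I_w=0.$$

This relation has fewer words of length d and no longer words, so all its coefficients vanish. Hence $c_{0v}$ and $c_{1v}$ do not depend on u, and

$$c_v'=-c_{0v}\varphi_0-c_{1v}\varphi_1.$$

The right-hand side has residue 1 at u = 1/x_b. The derivative of a rational function has no nonzero residue, a contradiction. ∎

For k binary tapes, take separate copies $x_{i0},x_{i1},u_i,J_i,\delta_i$ for each tape i, and one more variable t. Let

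$$\mathcal M=K[t,x_{10},x_{11},\dots,x_{k0},x_{k1}][[u_1,\dots,u_k]].$$

For w ∈ W, let $I_w$ be the product of the $I_{w_i}$, each written in the variables of its own tape. These products are linearly independent over K, by Lemma 7 and because different tapes use disjoint variables. For a series F, define

$$\Phi(F)=\sum_{w\in W}F(w)\,t^{|w|}I_w\in\mathcal M.$$

The sum converges because every term of $I_w$ has total u-degree at least |w|. The coefficient of $t^d$ in Φ(F) is the finite sum $\sum_{|w|=d}F(w)I_w$. Hence **Φ is injective**.

## 3. A recurrence of polynomial order

Let 𝒜 be the K-algebra on the 5k+1 generators $t,x_{ia},J_i,\delta_i,u_i$, in which all pairs of generators commute except that

$$\delta_ix_{ia}=x_{ia}\delta_i+x_{ia}^2,\qquad u_iJ_i=J_iu_i+J_i^2.\tag{4}$$

The corresponding operators on ℳ satisfy these relations. The first is the Leibniz rule. The second holds on $u^n$ because

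$$\frac1{n+1}-\frac1{n+2}=\frac1{(n+1)(n+2)}.$$

So ℳ is a left 𝒜-module.

The algebra 𝒜 is obtained from the commutative polynomial ring K[t,x,J] by adjoining δᵢ and uᵢ as differential operators, for the commuting derivations $\sum_a x_{ia}^2\,\partial/\partial x_{ia}$ and $J_i^2\,\partial/\partial J_i$ respectively. It is thus an iterated Ore extension. Its ordered monomials form a basis, and it is left Noetherian by the Hilbert basis theorem.

We need one published degree bound. An algebra on generators z₁,…,z_N is *quadric of solvable type* for a given monomial order if:

- its ordered monomials form a basis;
- for i < j, we have $z_jz_i=c_{ij}z_iz_j+q_{ij}$, where $c_{ij}$ is a nonzero scalar and $q_{ij}$ is a combination of monomials of degree at most 2 that are smaller than $z_iz_j$.

**Theorem (Aschenbrenner–Leykin [AL, Theorem 0.1]).** *In such an algebra, every left ideal generated in degree at most d has a Gröbner basis whose elements have degree at most $2(d^2/2+d)^{2^{N-1}}$.*

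For d ≥ 4 and N ≥ 3, this bound is at most $d^{2^N}$. Recall that the leading monomial of every nonzero element of the ideal is divisible by that of some element of the Gröbner basis.

**Lemma 8.** *Let M be an n × n matrix over 𝒜 with entries of degree at most 3, and let $\lambda\in K^{1\times n}$. There are $h\le(n+3)^{2^{5k+4}}$ and $P_0,\dots,P_{h-1}\in\mathcal A$ such that*

$$\lambda M^h=\sum_{j<h}P_j\,\lambda M^j.\tag{5}$$

*Proof.* The left submodules of $\mathcal A^{1\times n}$ generated by λ, λM, …, λMʲ form an ascending chain. So (5) holds for some exponent h₀. We must find a small exponent.

Let R = 𝒜[η,τ,ξ], with three new central variables. Order monomials lexicographically, with

$$\xi>\tau>\eta>\text{all }u_i,\delta_i>\text{all }J_i,x_{ia},t.$$

By (4), R is quadric of solvable type on N = 5k+4 generators.

Put $e_i=\xi^i\eta^{n-i}$ for 0 ≤ i ≤ n. Let 𝔞 be the left ideal generated by

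$$e_0-\sum_{j=1}^n\lambda_je_j\qquad\text{and}\qquad \tau e_i-\sum_{j=1}^nM_{ij}e_j\quad(1\le i\le n).\tag{6}$$

These generators have degree at most n+3.

Grade R by the total degree in ξ and η. The ideal 𝔞 is graded, and its components of degree less than n are zero. The component Rₙ is the free 𝒜[τ]-module on e₀,…,eₙ, and 𝔞ₙ is the submodule generated by (6).

Define a left 𝒜-linear map $\pi:R_n\to\mathcal A^{1\times n}$ by sending τʲe₀ to λMʲ, and τʲeᵢ to the i-th row of Mʲ for i ≥ 1. It kills the elements (6) and satisfies π(τf) = π(f)M. Hence it kills 𝔞ₙ. Modulo 𝔞ₙ, every element of Rₙ is an 𝒜-combination of e₁,…,eₙ, and π is injective on these combinations. So ker π = 𝔞ₙ. In particular, for Q_j ∈ 𝒜,

$$\Big(\sum_jQ_j\tau^j\Big)\eta^n\in\mathfrak a\quad\Longleftrightarrow\quad\sum_jQ_j\,\lambda M^j=0.\tag{7}$$

The relation with exponent h₀ therefore gives an element of 𝔞 with leading monomial $\tau^{h_0}\eta^n$. By the Aschenbrenner–Leykin theorem, some g ∈ 𝔞 of degree at most $(n+3)^{2^N}$ has leading monomial $\tau^h\eta^m$ with m ≤ n.

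Replace g by its graded component of degree m. This is a nonzero element of 𝔞, so m = n. By the choice of order, g does not involve ξ, it has degree h in τ, and the coefficient of $\tau^h\eta^n$ is a nonzero scalar. Dividing by this scalar and applying (7) gives (5). ∎

## 4. Proof of Theorem 1

**Reduction to binary alphabets.** Encode the letters of each tape by distinct binary words of length ℓ = ⌈log₂σ⌉. The encoding is injective on W and does not decrease length.

For each tape, and each nonempty binary word v on it with |v| < ℓ, introduce the columns vY and Yv as new nonterminals. Their equations are (av)Y = a(vY) and Y(va) = (Yv)a. The encoded series is then defined by a grammar of the form (1) with s′ ≤ 4kσs nonterminals. We continue to call it F, and write $a_i$ for the letter a ∈ {0,1} on tape i.

**Linearisation.** Apply Φ entrywise, and set

$$y=\Phi(Y),\qquad r_i=\sum_aB_{a_i}\Phi(Ya_i),\qquad q=y-\sum_ir_i,\qquad z_{ia}=(1-u_ix_{ia})^{-1}y-y.$$

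Equations (1), (2) and (3) give

$$\begin{aligned}
q&=\beta+\sum_{i,a}tJ_ix_{ia}\,A_{a_i}(y+z_{ia}),\\
r_i&=J_i\delta_i\,r_i+\sum_a tJ_ix_{ia}\,B_{a_i}y,\\
z_{ia}&=u_ix_{ia}\,(y+z_{ia}).
\end{aligned}$$

Substitute y = q + Σ rᵢ, and stack q, the rᵢ and the $z_{ia}$ into one column Z of length n = (3k+1)s′. We obtain

$$Z=\gamma+MZ,\qquad \Phi(F)=\lambda Z.$$

Here γ and λ have entries in K. Every entry of M is a K-linear combination of the elements

$$tJ_ix_{ia},\qquad J_i\delta_i,\qquad u_ix_{ia}.\tag{8}$$

Each operator in (8) raises the total u-degree by exactly one. So the component of Φ(F) of total u-degree j is

$$f_j=\lambda M^j\gamma\in\mathcal M.$$

**The bound.** Put $H=(20k^2\sigma s)^{2^{5k+4}}$. Since n+3 ≤ 20k²σs, Lemma 8 gives a relation (5) with h ≤ H. Apply both sides to the column $M^l\gamma\in\mathcal M^n$. This yields

$$f_{h+l}=\sum_{j<h}P_jf_{j+l}\qquad(l\ge0).$$

So if $f_0,\dots,f_{H-1}$ vanish, then every $f_j$ vanishes. Since Φ is injective,

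$$F=0\quad\Longleftrightarrow\quad f_0=\dots=f_{H-1}=0.\tag{9}$$

The polynomial $f_j$ depends only on the coefficients F(w) with |w| ≤ j. This proves the length bound.

**The algorithm.** Compute the columns Mʲγ for j < H by applying M repeatedly, and test (9). No Gröbner basis needs to be computed.

The entries are commutative polynomials in 3k+1 variables, of degree less than H in each variable. Each therefore has at most $H^{3k+1}$ coefficients.

Let c be a common denominator of the input. One application of M multiplies a common denominator of the coefficients by at most c·H!. It multiplies the sum of their absolute values by at most $(nH)^{O(1)}2^{O(L)}$. So all numbers have bit length polynomial in H and L. The total time is $(HL)^{O(k)}=L^{2^{O(k)}}$. ∎

## 5. Proof of Theorem 2

We may extend K, so assume it is infinite. Let $X_N$ be a tuple of generic N × N matrices, one for each letter, whose entries are independent indeterminates. We use two known facts.

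**(A)** (Amitsur [Am].) The matrices $X_N$ generate a division algebra $D_N$ inside the N × N matrices over the field of rational functions in their entries. Consequently a matrix of rank m over $D_N$ has ordinary rank mN.

**(B)** (Derksen–Makam [DM]; see also [IQS].) Let Λ be a matrix with at most n rows and at most n columns, whose entries have degree at most one in the letters. Then rank $\Lambda(X_N)/N$ has the same value for all N ≥ n.

Any series can be evaluated at $X_N$, or at a tuple obtained from it by setting some entries to zero. The value is a matrix of commutative power series. We take ranks over the fraction field.

Transpose the grammar, so that Y is a row, F = Yα, and

$$Y=\beta+\sum_a aYA_a+YB,\qquad B=\sum_a aB_a.$$

We may assume α ≠ 0. Put n = (s+1)(s²+1). Then sn² + s²n + s ≤ 21s⁷. Suppose that F vanishes on all words of length at most sn² + s²n + s. We show that F = 0.

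**Step 1: left quotients.** Define $Y_w(v)=Y(wv)$ and $G_w=Y_w\alpha$. Comparing coefficients gives

$$Y_{aw}=Y_wA_a+Y_{aw}B+\kappa_{aw}$$

for a constant row $\kappa_{aw}$. With S = (I−B)⁻¹, this says $Y_{aw}=(Y_wA_a+\kappa_{aw})S$.

Define columns of series by

$$v_\varepsilon=\alpha,\qquad z_w=Sv_w,\qquad v_{wa}=A_az_w.$$

Applying the preceding identity to the letters of w in turn gives

$$G_w=Yv_w+r_w,\tag{10}$$

where $r_w$ is a K-linear combination of entries of the columns $z_{w'}$, for proper prefixes w′ of w.

Choose a maximal prefix-closed set U of words for which the columns $v_w(X_n)$, w ∈ U, are right linearly independent over $D_n$. Let m = |U|. Then 1 ≤ m ≤ s, and all words in U ∪ UΣ have length at most s.

Stack the columns $z_w$, w ∈ U, into one column z. The equations $(I-B)z_\varepsilon=\alpha$ and $(I-B)z_{wa}=A_az_w$ take the form Λ₀z = b. Here b is constant, and Λ₀ is an ms × ms matrix with entries of degree at most one and unitriangular constant term. For w ∈ U ∪ UΣ, both $v_w$ and $r_w$ are affine functions of z over K.

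**Step 2: vanishing in dimension n.** Scale $X_n$ by a new variable t. The entries of $Y(tX_n)$ solve a linear system of size sn². The matrix $\Lambda_0(tX_n)$ has size at most s²n. Both coefficient matrices have degree at most one in t and are invertible at t = 0.

By Cramer's rule and (10), for w ∈ U ∪ UΣ each entry of $G_w(tX_n)$ is a fraction in t. Its numerator has degree at most sn² + s²n, and its denominator is nonzero at t = 0. By hypothesis, all its Taylor coefficients up to that degree vanish. Hence

$$G_w(X_n)=0\qquad(w\in U\cup U\Sigma).\tag{11}$$

**Step 3: a rank condition in all larger dimensions.** Fix w ∈ UΣ ∖ U. Let Θ be the (s+1) × (m+1) matrix whose columns are $\binom{v_{w'}}{r_{w'}}$, for w′ ∈ U ∪ {w}.

By (10) and (11), the last block row of $\Theta(X_n)$ is a left combination of the other block rows. By maximality of U, rank $\Theta(X_n)=mn$.

Each column of Θ has the form c + CΛ₀⁻¹b, with c and C constant. So Θ is the Schur complement of m+1 diagonal copies of Λ₀ in a matrix with entries of degree at most one. That matrix has at most (m+1)ms + s + 1 ≤ n rows and columns. By (B),

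$$\operatorname{rank}\Theta(X_N)=mN\qquad(N\ge n).\tag{12}$$

**Step 4: a homogeneous equation.** Let ρ be a generic block upper triangular tuple, with any number d of diagonal blocks ρ₁,…,ρ_d, each of size n.

Choose an m × m submatrix V of $(v_{w'})_{w'\in U}$ that is invertible over $D_n$. Each V(ρᵢ) is invertible. So V(ρ) is invertible over the ring of block upper triangular matrices.

By specialising (12), we get rank Θ(ρ) ≤ mdn. The block columns indexed by U already attain this rank. So the block column indexed by w is a right combination of them. Its coefficients are obtained by applying V(ρ)⁻¹ to the corresponding rows of $v_w(\rho)$. By (10), $G_w(\rho)$ is the same combination of the $G_{w'}(\rho)$, w′ ∈ U.

Let G be the row $(G_{w'})_{w'\in U}$. Since F vanishes on U, we have $G_{w'}=\sum_a aG_{w'a}$ for w′ ∈ U. Therefore

$$G(\rho)=\sum_a\rho(a)\,G(\rho)\,C_a.\tag{13}$$

Here each $C_a$ is an m × m matrix of block upper triangular matrices. Its j-th diagonal part $C_a^{(j)}$ depends only on ρ_j.

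**Step 5: conclusion.** The diagonal blocks of G(ρ) vanish by (11). Let i < j, and suppose that all blocks closer to the diagonal than (i,j) vanish. By (13), the (i,j) block T of G(ρ) satisfies

$$T-\sum_a\rho_i(a)\,T\,C_a^{(j)}=0.$$

The determinant of this linear system is a polynomial in the entries of ρᵢ, with constant term 1 and with coefficients depending only on ρ_j. It is nonzero because ρᵢ and ρ_j have independent entries. So T = 0, and by induction G(ρ) = 0.

In particular $F(\rho)=G_\varepsilon(\rho)=0$ for every d. Thus every homogeneous component of F vanishes on upper triangular matrices of every size. The transition matrices of the path automaton of a word w are upper triangular, and evaluation at them reads off F(w). Hence F = 0. ∎

## 6. Applications

### Grammars and one-turn automata

General linear rules X → vX′w and X → w can be split into one-letter rules, using polynomially many new nonterminals. What remains is (1) with an additional term EY, where the constant matrix E records the unit rules X → X′.

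If $\sum_jE^j$ converges, we remove this term by multiplying the other terms by (I−E)⁻¹. This takes polynomial time and preserves the total weight of the derivations of every word.

Suppose the weights are nonnegative and every word has finite total weight. Delete the nonterminals that occur in no complete derivation of positive weight. Then $\sum_jE^j$ does converge. Indeed, an infinite entry at (X,X′), combined with one derivation reaching X and one completing X′, would give some word infinite weight. This applies to grammars with finite multiplicities, and in particular to unambiguous grammars.

A *one-turn pushdown automaton* has rising and falling states, and three kinds of transition:

- pushes, between rising states;
- pops of a specified symbol, between falling states;
- neutral transitions, which ignore the stack and never lead from a falling state to a rising one.

Runs lead from a rising initial state to a falling final state, and begin and end with an empty stack. Each transition e has a label [e], which is a weight times a word.

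For p rising and q falling, introduce nonterminals with the equations

$$\begin{aligned}
X_{pq}&=X'_{pq}+\sum_{e:p\to p'}[e]\,X_{p'q},\\
X'_{pq}&=\sum_{e:q'\to q}X'_{pq'}\,[e]+\sum_{(e,e')}[e]\,X_{p'q'}\,[e']+\sum_{e:p\to q}[e].
\end{aligned}\tag{14}$$

The sums over single transitions range over neutral transitions, with p′ rising and q′ falling. The pairs (e,e′) consist of a push p → p′ and a pop q′ → q of the same symbol.

Derivations correspond bijectively to runs. To parse a run, remove its initial rising neutral transitions, and then its final falling neutral transitions. What remains is either the single transition from rising to falling, or a run enclosed by a push and its matching pop.

Corollary 3 now follows from Theorem 1 with k = 1. ∎

### Probabilistic programs and tapes

An *in-place generator* g has a width b ≥ 1 and a number of exits e ≥ 1. In tape notation its type is $A^b\to A^b\oplus\dots\oplus A^b$, with e summands. An *interpretation* consists of a countable set S and, for each generator, a substochastic kernel from $S^b$ to $S^b\times\{1,\dots,e\}$.

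A *program* on k registers is a finite flowchart. Each node does one of the following:

1. It chooses a successor with rational probabilities of sum at most one.
2. It applies a generator to a tuple of distinct registers, overwrites them, and branches on the exit.
3. It permutes the registers.
4. It pushes a symbol, or pops a symbol and branches on it.
5. It halts with one of finitely many result labels.

The program is *linear* if its nodes can be divided into rising and falling ones as above, so that it never pushes after it has popped. This covers arbitrary loops, and mutual recursion with at most one call per activation.

Under an interpretation, a program denotes a substochastic kernel from $S^k$ to $S^k\times\text{labels}$. It is obtained by summing over the runs that halt with an empty stack. Two programs are *equivalent* if their kernels agree under every interpretation.

By the matrix normal form of [BC], a probabilistic tape with input $A^k$ over single-exit in-place generators is such a program without cycles or stack. Feedback along ⊕ adds the cycles.

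*Proof of Corollary 4.* Store the current permutation of the registers in the control state, at the cost of a factor k! in size. Data then stay in place until the end of the run, and the final permutation becomes part of the result label.

An *event* records a generator, the registers to which it is applied, and the exit taken. The *history* of a run is the k-tuple whose i-th component lists the events touching register i. The *weight* of a run is the product of the probabilities used at its nodes of type 1. Let $F_{P,\ell}(w)$ be the total weight of the halting runs of P with label ℓ and history w.

The runs with a given sequence of events have total weight at most one. Indeed, prescribing the successive exits turns the program into a Markov chain, in which these runs are mutually exclusive. Each history arises from finitely many event sequences, so $F_{P,\ell}(w)$ is finite. By (14) and the removal of unit rules, $F_{P,\ell}$ is defined by a k-tape linear grammar over ℚ. That grammar is computable in time polynomial in k! and the size of P.

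We claim that P and Q are equivalent if and only if $F_{P,\ell}=F_{Q,\ell}$ for every ℓ. Theorem 1 then finishes the proof.

Suppose the series agree. Take two event sequences with the same history. The first event of one is first on each of its registers. So its first occurrence in the other sequence is preceded only by events on disjoint registers. Moving it to the front and using induction, we see that the sequences differ by swaps of adjacent events on disjoint registers. The kernels of such events commute. Thus the composite kernel of a run depends only on its history and label, and P and Q denote the same kernel.

Conversely, interpret a value as a pair consisting of a register number and a finite list of events. A generator chooses its exit uniformly. It reads the register numbers from its arguments and appends the resulting event to each of their lists. Start with the value (i,ε) in register i.

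The final values determine the history w and the final permutation. The probability of the outcome with label ℓ and history w is $F_{P,\ell}(w)$ times the product of the factors 1/e over the events of the run. This product is positive and depends only on w. So equality of the kernels implies equality of the series. ∎

The interpretation in the last step is stochastic. Equivalence is therefore the same whether or not actions are allowed to fail.

### Skew circuits

A noncommutative circuit is *skew* if every product gate has a variable or a constant as one of its two inputs.

*Proof of Corollary 5.* The gates of a skew circuit satisfy a linear system with acyclic unit rules. So its output F is defined by a one-tape linear grammar with at most s+1 nonterminals. Encode the variables in binary as in Section 4, and let H be the corresponding bound. It is polynomial in m and s.

Suppose F ≠ 0. By (9), some $f_j$ with j < H is nonzero. By (8), we have $f_j=u^jg(t,x_0,x_1)$, where g is homogeneous of degree j in x₀, x₁ and has degree at most j in t. Hence g(t,1,x₁) is nonzero at some point (t,x₁) of the grid {0,…,H−1}².

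At each grid point, with x₀ = 1, let $T_a$ be the rational matrix of the operator $f\mapsto tJ(\varphi_af)$ on K[u]/(u^H). Assign to each circuit variable the product of the matrices $T_a$ along its code word.

By (2), the value of F at this tuple sends 1 to the specialisation of Φ(F) modulo $u^H$. This is nonzero for at least one grid point. The direct sum over all grid points is the required tuple. It has dimension H³, and its entries are computable in polynomial time. ∎
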